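\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Thin-thick diagrams and the outer Lipschitz classification of complex surface germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a thin-thick diagram to every reduced complex analytic surface germ. It consists of Seifert manifolds indexed by rates and glued along tori, together with weighted finite coverings that record how the sheets of the surface approach one another. We prove that two germs are bi-Lipschitz homeomorphic for the outer metric if and only if their diagrams are isomorphic. The singularities need not be normal or isolated, and the homeomorphisms are arbitrary. It follows that bi-Lipschitz homeomorphic surface germs are subanalytically bi-Lipschitz homeomorphic, hence blow-spherically equivalent.
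\end{abstract}
\maketitle

\section{Introduction}

A singular germ carries an inner metric, given by lengths of paths, and an outer metric, given by Euclidean distance. Birbrair, Neumann and Pichon \cite{BNP} classified normal complex surface germs for the inner metric by iterating their thick-thin decomposition, and Cherik \cite{Ch} recently treated non-isolated singularities. The outer classification is finer. It has no moduli \cite{Mo}, and it is known for complex curves \cite{PT,Fe,NP1}. For normal surfaces, Neumann and Pichon recovered from the outer metric the multiplicity, the topology of the generic discriminant and other analytic invariants \cite{NP2}. They also proved the outer equivalence of certain superisolated singularities \cite{NP3}. To our knowledge no complete outer invariant of complex surfaces has been available, even for normal hypersurfaces in $\C^3$. For the corresponding problem on real surfaces see \cite{BG,GS}.

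This paper gives such an invariant for all reduced germs of pure dimension two. Our starting point is the description, by Birbrair, Fernandes and Grandjean \cite{BFG}, of a germ which is not normally embedded. Near a simple direction its spherical modification consists of pages glued along the tangent link, and the number of pages is a blow-spherical invariant. We retain more than this number. As the direction moves, the pages form a covering of a part of the tangent link, and any two pages have an order of contact. This description breaks down along finitely many complex lines, around which lies the thin zone. There we magnify the germ along a Puiseux arc, find a new complex curve with a new covering, and repeat. The process ends. It produces a graph manifold whose pieces carry rates and weighted coverings, and whose thin pieces fibre over a tower of circles. We call this object the thin-thick diagram.

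Our main result is that the diagram determines the outer Lipschitz geometry and is determined by it (Theorem \ref{main}). No regularity is assumed of the bi-Lipschitz maps. As a consequence, an arbitrary bi-Lipschitz homeomorphism of complex surface germs can be replaced by a subanalytic one (Corollary \ref{sub}). The analogous statement for pairs of real polyhedral germs is false \cite{KLPS}. An example shows that the monodromy of the coverings cannot be replaced by their degrees and contact orders. We do not determine which diagrams occur.

We first study a single annular region between two rates, and then the whole germ. Several ideas come from earlier work. The decomposition is modelled on the carrousels of \cite{BNP,NP2}, and the tree we keep resembles the riso-tree of \cite{BH}. Reading contact orders from the components of small balls is the method of \cite{NP1}, and the use of rescaled limits follows \cite{Sa}. The new steps are the weighted coverings and their gluing, the proof that a bi-Lipschitz map preserves the scale at which the surface stops being a product, and the deformation of such a map into an isomorphism of diagrams.

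\section{Annular Case}

Let $(X,0)\subset(\C^{N+1},0)$, $N\ge2$, be a reduced complex analytic germ of pure dimension two, with multiplicity $m$ and tangent cone $T_0X$. Distances are Euclidean. We write $f\lesssim g$ if $f\le Cg$ near the origin for some constant $C$, and $f\approx g$ if also $g\lesssim f$.

Choose linear coordinates $(t,w)\in\C\times\C^N$ such that $\{t=0\}$ contains no component of $T_0X$, and put $r=|t|$. An \emph{arc} is a convergent Puiseux series $c(t)$ with values in $\C^N$ and order at least $1$. We work on the cover $t=\tau^n$, with $n$ sufficiently divisible.

Fix $N(N-1)m+1$ linear forms $x_1,x_2,\dots$ on $\C^N$, any $N$ of which are independent, such that each $\ker(t,x_j)$ meets $T_0X$ only at $0$. For such a form $x$, the map $(t,x):X\to\C^2$ is finite of degree $m$. Denote its local sheets by $w_1,\dots,w_m$. There is a curve $\Delta_x\subset\C^2$ outside which the map is a covering and each coordinate of each $w_j-w_l$ vanishes either identically or nowhere. Indeed, take the branch locus and add, for each coordinate $z$, the zero set of the lowest nonzero coefficient of $\prod_{j\ne l}(T-z(w_j-w_l))$. The branches of $\Delta_x$ other than $t=0$ are Puiseux series $x=\delta(t)$, which we call its \emph{roots}.

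\medskip
\noindent{\bf Notation.} $S$ is the finite set of arcs $c$ lying on $X$ such that $x_j(c)$ is a root of $\Delta_{x_j}$ for some $j$.
\medskip

Let $c$ be an arc, $x$ one of the forms, and $1\le a<b\le\infty$, with finite endpoints rational. Put $\xi=x(w-c(t))$ and consider the chart
$$\tau=uv,\quad \xi=t^au^{n(b-a)}\quad(b<\infty),\qquad\qquad \tau=v,\quad\xi=t^au^n\quad(b=\infty).$$
In the first case $t^b/\xi=v^{n(b-a)}$. With the convention $r^\infty=0$, small values of $(u,v)$ with $uv\neq0$ cover the region $r^b\ll|\xi|\ll r^a$.

\begin{definition}
The interval $(a,b)$ is \emph{adapted} to $(c,x)$ if, for some $n$, the sheets $w_j$ are holomorphic in $(u,v)$ near $0$, and the coordinates of each of the vectors $w_j-c$ and $w_j-w_l$, $j\neq l$, generate a principal monomial ideal.
\end{definition}

\begin{lemma}\label{adapt}
Given $(c,x)$, there is a finite set of rational numbers such that every interval avoiding it is adapted. If $(a,b)$ is adapted to $(c,x)$ and $\ord(\tilde c-c)\ge b$, it is adapted to $(\tilde c,x)$.
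\end{lemma}

\begin{proof}
Start with the orders of $\delta-x(c)$, for $\delta$ a root of $\Delta_x$. If $(a,b)$ avoids them, each $x-\delta$ is a monomial times a unit, so $\Delta_x$ pulls back into $\{uv=0\}$. By the Abhyankar--Jung theorem, the sheets are holomorphic once $n$ is replaced by a multiple.

Along $|\xi|=r^s$, the order in $r$ of a monomial is an affine function of $s$. For each of our ideals, the minimum of these functions over the monomials of the generators has finitely many breaks, given by the Newton polygon. Add the breaks to the set. The chart of a subinterval maps to the chart of $(a,b)$ by monomials. If the subinterval has no break, the minimizing monomial divides all the others in the new chart, and generates the ideal.

For the last assertion, $\tilde c-c$ is divisible by $\xi v$. So the two charts differ by multiplying $u$ and $v$ by units. The ideal of $w_j-c$ contains $\xi$, and is therefore unchanged by Nakayama's lemma.
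\end{proof}

Suppose that $(a,b)$ is adapted to $(c,x)$. The generator of the ideal of $w_j-c$ divides $\xi$. Hence $(w_j-c)/\xi$ either tends to infinity as $(u,v)\to0$, or is holomorphic. In the second case we call $w_j$ a \emph{near sheet}, and we call the value $\lambda_j$ of this quotient at the origin its \emph{direction}. Note that $x(\lambda_j)=1$. Differentiating, and using $|dc|\lesssim|dt|$, we get on near sheets
\begin{equation}\label{lip}
|dw_j|\lesssim |dt|+|d\xi|.
\end{equation}
For two near sheets there are rational numbers $\alpha_0,\alpha_1$ with
\begin{equation}\label{contact}
|w_j-w_l|\approx r^{\alpha_0}|\xi|^{\alpha_1}.
\end{equation}
Their \emph{contact function} is $\kappa(s)=\alpha_0+\alpha_1s$. If $\lambda_j\ne\lambda_l$, then $\kappa(s)=s$. Otherwise the sheets are called \emph{tangent}. In that case $|w_j-w_l|/|\xi|\to0$ as $(u,v)\to0$, and $\kappa(s)>s$ on $(a,b)$.

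Now let $(a,b)$ be adapted to $(c,x_j)$ for every $j$. Consider a point of $X$ with $r^b\ll|w-c|\ll r^a$. One of $x_1,\dots,x_N$ satisfies $|x_j(w-c)|\approx|w-c|$ there, so the point lies on a near sheet for that form. Thus the line spanned by $w-c$ is close to one of at most $Nm$ fixed lines. At most $N-1$ of our forms vanish on a given line. Let $x$ be the first form which vanishes on none of them. Then \emph{all} the points considered lie on near sheets for $x$.

\begin{definition}
For this form $x$ and a small $\epsilon>0$, the \emph{annulus} $A(c;a,b)$ is the union of the near sheets over $r^b/\epsilon\le|\xi|\le\epsilon r^a$, $\xi\ne0$. It is \emph{active} if some contact function is not constant.
\end{definition}

For rational $q\ge1$, use the rescaled coordinate $y=(w-c)/t^q$. Let $X_{c,q}$ be the closure of $X\cap\{t\neq0\}$ in the $(\tau,y)$-space, and let $C_{c,q}$ be its intersection with $\{\tau=0\}$.

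\begin{definition}
A point of $C_{c,q}$ is \emph{flat} if, for suitable $n$, the set $X_{c,q}$ is near this point a finite union of holomorphic graphs over a bidisc, whose coordinates are $\tau$ and a linear form in $y$, such that the graphs agree at $\tau=0$ and $|w_j-w_l|\approx r^{\kappa_{jl}}$ for constants $\kappa_{jl}>q$.
\end{definition}

Near a flat point $C_{c,q}$ is a smooth curve. Changing $c$ by an arc of order at least $q$ only translates $y$, and preserves flatness.

\begin{proposition}\label{flat}
1) If $A(c;a,b)$ is not active and $0\in C_{c,a}$, then $0$ is flat.

2) If no $c'\in S$ satisfies $\ord(c'-c)>a$, then $A(c;a,b)$ is not active.
\end{proposition}

\begin{proof}
Take $\epsilon\ll\epsilon_1\ll1$. Let $Z$ be the part of $X$ where $\tau\ne0$, $|w-c|\le\epsilon_1r^a$ and $|\xi|<\epsilon r^a$. On $|w-c|=\epsilon_1r^a$ we have $|\xi|\approx|w-c|$, so $Z$ avoids this boundary. Hence $Z$ is a finite branched covering of the family of discs $\{\tau\ne0,\ |\xi|<\epsilon r^a\}$. Over $|\xi|>r^b/\epsilon$ it consists exactly of the near sheets. If there are none, $Z$ is empty and there is nothing to prove.

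1) Choose a generic linear form $z$ on $\C^N$. Since the contact functions are constant, each $z(w_j-w_l)$ is a power of $\tau$ times a unit of $\C\{u,v\}$. The product of these differences over the sheets of $Z$ is holomorphic on each disc, and has winding number zero along the circles of the annulus. So it has no zero, and $Z$ is unramified. After enlarging $n$, its sheets are single valued.

The maximum principle applied to $w_j-w_l$ and to $1/z(w_j-w_l)$ gives $|w_j-w_l|\approx r^{\kappa_{jl}}$ on the whole disc. Here $\kappa_{jl}>a$, because $\kappa_{jl}\ge s$ for all $s\in(a,b)$. The maps $(w_j-c)/t^a$ are bounded holomorphic functions of $(\tau,\xi/t^a)$. They extend across $\tau=0$ and agree there.

2) Suppose that a root $\delta$ of $\Delta_x$ satisfies $\ord(\delta-x(c))>a$. Then $Z$ contains an arc $c'\in S$ over $\delta$, and $\ord(c'-c)\ge a$. Equality is impossible, since it would give $|\xi|\approx r^a$ along $c'$. This contradicts the hypothesis. So $\Delta_x$ misses the discs, $Z$ is unramified, and each coordinate of $w_j-w_l$ vanishes identically or nowhere on them. A coordinate generating the ideal of $w_j-w_l$ has winding number $\alpha_1$ along the circles of the annulus. Hence $\alpha_1=0$.
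\end{proof}

\section{General Case}

The curve $C_{0,1}$ is an affine chart of $\PP(T_0X)$. Apply Lemma \ref{adapt} and Proposition \ref{flat} with $a=1$ and linear arcs $c$. They show that all but finitely many points of $\PP(T_0X)$ are flat. We now choose $t$ anew, so that every point of $\PP(T_0X)\cap\{t=0\}$ is flat in some affine chart, and we define $S$ with this choice.

\begin{definition}
Let $Q=\{1=q_0<\dots<q_k\}$ be a set of rational numbers and put $q_{k+1}=\infty$. The set $Q$ is \emph{admissible} if it contains $\ord(c-c')$ for all distinct $c,c'\in S$, and each $(q_{i-1},q_i)$ is adapted to all $(c,x_j)$ with $c\in S$.
\end{definition}

Admissible sets exist by Lemma \ref{adapt}, and remain admissible when enlarged. Fix one. For $1\le i\le k+1$, a \emph{cluster of level $i$} is a class of $S$ for the relation $\ord(c-c')\ge q_i$, or equivalently $\ord(c-c')>q_{i-1}$. The clusters form a tree, to which we add a root of level $0$. The \emph{centre} $c_B$ of a cluster $B$ of level $i$ is the common truncation of its arcs to the terms of order less than $q_i$. By Lemma \ref{adapt} the annulus $A_B=A(c_B;q_{i-1},q_i)$ is defined. Let $\Lambda_B$ be its set of directions.

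The root is \emph{retained}, and a cluster $B$ is \emph{retained} if its parent is retained and $A_B$ is active. The group $\mu_n$ of roots of unity acts on $\tau$ and permutes all these objects.

For a retained $B$ of level $1\le i\le k$ put $C_B=C_{c_B,q_i}$. For the root put $c_B=0$ and $C_B=\PP(T_0X)$. Each child $B_1$ gives a point $y_{B_1}=\lim(c_{B_1}-c_B)/t^{q_i}$, and distinct children give distinct points. Every point $y_0\in C_B$ is flat, except possibly the points of retained children. For the point of any other child this is Proposition \ref{flat}(1). If $y_0$ is the point of no child, apply both parts of the proposition to $c=c_B+y_0t^{q_i}$.

Cut $C_B$ along the limits of the inner boundary of $A_B$ (absent for the root) and of the outer boundaries of the annuli of the retained children. Discard the neighbourhoods of infinity and of the points $y_{B_1}$ so obtained. What remains is a compact smooth surface $\Sigma_B$ made of flat points. Near its boundary, $C_B$ is the union of the limits of near sheets. By \eqref{contact}, two such limits coincide if $\kappa(q_i)>q_i$ and are disjoint otherwise. For $i\ge1$ the surface $\Sigma_B$ lies in $\C^N$, so it has no closed component.

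\medskip
\noindent{\bf Notation.} For $i\ge1$, with $B$ running through the retained clusters of level $i$, put
$$\Theta_i=\Big(\bigsqcup_BS^1\Big)/\mu_n,\quad K_i=\Big(\bigsqcup_BS^1\times\Lambda_B\times S^1\Big)/\mu_n,\quad V_i=\Big(\bigsqcup_BS^1\times\Sigma_B\Big)/\mu_n,$$
the last only for $i\le k$. The first circle has coordinate $\tau/|\tau|$, and the last circle of $K_i$ has coordinate $\psi=\arg\xi$. We write $\theta=\arg t$. Let $V_0$ be the part of the tangent link $T_0X\cap S^{2N+1}$ lying over the surface $\Sigma_B$ of the root.
\medskip

Each $\Theta_i$ is a union of circles, and passing to the parent gives a covering map from $\Theta_{i+1}$ to a union of components of $\Theta_i$. On each circle of $\Theta_1$ the angle $\theta$ is a coordinate. The stabilizer of $B$ fixes $c_B$, and hence $\xi$. So each component of $K_i$ is the product of a circle of $\Theta_i$ with the $\psi$-circle.

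From now on $r$ denotes a positive semialgebraic $C^2$ function on $\C^{N+1}\setminus0$ with $r(\zeta p)=|\zeta|r(p)$ for $\zeta\in\C^*$, equal to $|t|$ near the tangent lines of the retained clusters of level $1$. Let $X^*$ be $X\cap\{0<r<r_0\}$ with the retained arcs of level $k+1$ removed. It is dense in $X$ near $0$.

Let $A_i\subset X^*$ be the union of the annuli of the retained clusters of level $i$. On $A_i$ define $s\in[q_{i-1},q_i]$ by $|\xi|=\epsilon_i(s)r^s$. Here $\log\epsilon_i$ is affine, $\epsilon_i(q_{i-1})=\epsilon$ and $\epsilon_i(q_i)=1/\epsilon$, except that $\epsilon_{k+1}\equiv\epsilon$ and $s<\infty$ on $A_{k+1}$.

\begin{theorem}[Iterated Thin-Thick Decomposition]\label{dec}
For small $\epsilon$ and $r_0$, the set $X^*$ is the union of $A_1,\dots,A_{k+1}$ and of zones $X_0,\dots,X_k$, where $X_i$ meets $A_i$ and $A_{i+1}$ along its boundary. There are finite coverings
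$$X_i\to V_i\times(0,r_0),\qquad A_i\to K_i\times\big([q_{i-1},q_i]\cap\R\big)\times(0,r_0),$$
whose last coordinate is $r$. Put $s=q_i$ on $X_i$, and $\sigma=r^s$ on $X^*$. Then:
\begin{enumerate}
\item[(a)] The Riemannian metric is uniformly equivalent to $dr^2+r^2g_0$ on $X_0$, to $dr^2+r^2d\theta^2+\sigma^2g_i$ on $X_i$ for $i\ge1$, and to $|dt|^2+|d\xi|^2$ on $A_i$. Here $g_i$ is any metric on $V_i$. On $A_i$ we have $|\xi|\approx\sigma$.
\item[(b)] Two distinct points of a fibre have a locally constant \emph{weight} $\kappa$. On $X_i$ it is a number $\kappa>q_i$, and their distance is $\approx r^\kappa$. On $A_i$ it is a contact function, and their distance is $\approx r^{\kappa(s)}$.
\item[(c)] Two distinct points of $\partial X_i$ lie in one fibre of $X_i$ if and only if they lie in one fibre of the adjacent annulus and $\kappa(q_i)>q_i$. Their weight in $X_i$ is then $\kappa(q_i)$.
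\item[(d)] There is $\gamma_0>0$ with the following property. Let $F_p$ be the fibre through $p\in X^*$, with its Euclidean distance. Then $p$ has a neighbourhood $U_p$ in $X$, containing all points of $X$ within $\gamma_0\sigma(p)$ of $p$, which is uniformly bi-Lipschitz to $D\times F_p$. Here $D\subset\R^4$ is a round ball of radius $\sigma(p)$, and $F_p$ lies over its centre.
\end{enumerate}
\end{theorem}

We call $X_0$ the \emph{thick zone}, its complement the \emph{thin zone}, and the components of $U_p$ the \emph{sheets at $p$}.

\begin{proof}
Send a point of $A_B$ to $(\tau/|\tau|,\lambda,\arg\xi,s,r)$, where $\lambda$ is the direction of its sheet. This is a covering whose fibres are formed by tangent sheets. Properties (a) and (b) are \eqref{lip} and \eqref{contact}. For (d), take the sheets tangent to that of $p$, over a ball in the $(t,\xi)$-space of radius a small multiple of $|\xi|$. These are uniformly Lipschitz graphs whose mutual distances vary by a bounded factor, so their union is bi-Lipschitz to a product. The other sheets are at distance $\gtrsim|\xi|$.

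Now let $B$ be retained of level $1\le i\le k$, and put $y=(w-c_B)/t^{q_i}$. Choose a $C^2$ map $\varpi(\tau,y)$, defined near $\{0\}\times\Sigma_B$ and with values in the flat part of $C_B$, such that $\varpi(0,y)=y$ for $y\in C_B$. Near each boundary circle we require
$$x(\varpi-y_*)=\xi/t^{q_i}.$$
Here $x$ and $\xi$ belong to the adjacent annulus, $y_*=0$ for $A_B$, and $y_*=y_{B_1}$ for a child. This formula defines $\varpi$ near the circle, because $x$ is a local coordinate on $C_B$ there. To extend it, interpolate with the map $y$ by a partition of unity, and take the nearest point of $C_B$. We do this $\mu_n$-equivariantly.

Let $X_i$ be the union over $B$ of the parts of $X$ where $\varpi\in\Sigma_B$, and map it by $(\tau/|\tau|,\varpi,r)$. As $\tau\to0$, the rescaled surface accumulates only on $C_B$. So a point enclosed by the inner boundary of $A_B$ either lies in $X_i$ or is enclosed by the outer boundary of the annulus of a retained child. This will give the decomposition by induction on $i$.

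Cover $\Sigma_B$ by finitely many charts as in the definition of flatness. In each chart the graphs converge to $C_B$ in the $C^1$ topology. So $\varpi(\tau,\cdot)$ is a uniformly bi-Lipschitz embedding on each graph, and our map is a covering. Since $dw=t^{q_i}dy+O(|dt|)$, we get (a). The fibres of $\varpi$ are uniformly transverse to the graphs, so two points of one fibre, on graphs $j$ and $l$, are at distance $\approx|w_j-w_l|\approx r^{\kappa_{jl}}$. This gives (b), and (d) follows as for the annuli. Two boundary points have the same image exactly when they have the same $(\tau,\xi)$ and their sheets have the same limit in $C_B$. This is (c).

For the root we argue in the same way in the spherical modification, with coordinates $(r,p/|p|)$. Now $\varpi$ takes values in the tangent link. Near the boundary it preserves $\theta$ and satisfies the displayed formula in the coordinate $y=w/t$. Flat charts again give the covering and (a)--(d), with $C^1$ convergence measured in the conical metric.
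\end{proof}

Restrict the coverings to fixed values of $r$ and $s$. We get coverings $M_i\to V_i$ and $E_i\to K_i$, independent of these values. By construction $\partial M_i=E_i\sqcup E_{i+1}$, with $E_0=\emptyset$. By (c), the map from $\partial M_i$ to $K_i\sqcup K_{i+1}$ factors through a covering $\partial V_i\to K_i\sqcup K_{i+1}$.

Glue the $M_i$ along the tori $E_i$ to get a compact $3$-manifold $M$ with boundary $E_{k+1}$. Then $X^*$ is the product of $(0,r_0)$ with the manifold obtained from $M$ by thickening each $E_i$ along the coordinate $s$. Let $\pi:X^*\to M$ be the map which forgets $r$ and collapses these thickenings. Put $M_{\ge i}=M_i\cup\dots\cup M_k$ and $M_{\ge k+1}=E_{k+1}$. Recording $\tau/|\tau|$ and the cluster of level $i$ gives fibre bundles $\beta_i:M_{\ge i}\to\Theta_i$ for $i\ge1$, compatible with the maps $\Theta_{i+1}\to\Theta_i$.

\begin{definition}
The \emph{thin-thick diagram} $\mathcal D_Q(X)$ consists of $M$ with its pieces $M_i$ and $E_i$, the weighted coverings $M_i\to V_i$ and $E_i\to K_i$, and the bundles $\beta_i$.

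A \emph{morphism} of diagrams is a continuous map $f:M\to M'$ such that:
\begin{enumerate}
\item $f(M_i)\subset M_i'$ and $f(E_i)\subset E_i'$;
\item $f$ maps each fibre of each covering bijectively onto a fibre, preserving weights;
\item $f$ maps each fibre of $\beta_i$ into a fibre of $\beta_i'$.
\end{enumerate}
It is an \emph{isomorphism} if it induces $C^1$ diffeomorphisms $M_i\to M_i'$ and $\Theta_i\to\Theta_i'$.
\end{definition}

\begin{remark}
The manifold $V_0$ is a circle bundle, and the other $V_i$ are mapping tori of periodic maps of surfaces. A weighted covering is determined by its monodromy, with values in the finite group of weight-preserving permutations of a fibre. A diagram is therefore specified by finitely many rational numbers and permutations. Adding a number $q$ to $Q$ only inserts a product layer $E_i\times[0,1]\to K_i\times[0,1]$ with weights $\kappa(q)$.
\end{remark}

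\section{Classification}

We use the following classical results; see \cite[Theorems 13.1 and 13.6]{He}, \cite{Ep} and \cite[Theorem 6.1]{Wa}.

\begin{theorem}[Nielsen, Baer, Waldhausen]\label{top}
Let $\varphi:P\to P'$ be a homotopy equivalence of compact connected orientable manifolds, restricting to a diffeomorphism $\partial P\to\partial P'$. Suppose that both are surfaces with nonempty boundary, or that both are Haken $3$-manifolds with incompressible, possibly empty, boundary. Then $\varphi$ is homotopic rel boundary to a diffeomorphism. For surfaces, this diffeomorphism is unique up to isotopy rel boundary.
\end{theorem}

\begin{theorem}[Classification]\label{main}
Let $(X,0)$ and $(X',0)$ be reduced complex analytic germs of pure dimension two, and let $Q$ be admissible for both. The germs are bi-Lipschitz homeomorphic for the outer metric if and only if $\mathcal D_Q(X)$ and $\mathcal D_Q(X')$ are isomorphic.
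\end{theorem}

The auxiliary choices for $X$ and $X'$ are arbitrary. In particular the theorem shows that the diagram does not depend on them. Primes will denote objects attached to $X'$.

\begin{proof}[Proof that isomorphic diagrams give equivalent germs]
Let $f$ be an isomorphism. The product structures give a homeomorphism $H:X^*\to X'^*$ which preserves $r$ and $s$, and induces $f$ on each $M_i$ and $E_i$. It suffices to prove that $H$ is Lipschitz. The same will then hold for $H^{-1}$, and $H$ will extend to the closures.

First, $H$ has bounded derivative on each zone and annulus. On the zones this follows from (a), since $f$ covers a diffeomorphism of $\Theta_1$ and so $|d\theta'|\approx|d\theta|$ in the thin zone. On the annuli, $\psi'$ is locally a $C^1$ function of $(\theta,\psi)$. Moreover $\log|\xi'/\xi|=\log(\epsilon_i'(s)/\epsilon_i(s))$ is bounded, with differential $O(|d\xi/\xi|+|dr/r|)$. As $|\xi|\lesssim r$, this gives $|d\xi'|\lesssim|d\xi|+|dt|$. Thus $H$ increases lengths of paths by a bounded factor.

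Take $p,\tilde p\in X^*$, and suppose first that $|p-\tilde p|\le\gamma_0\sigma(p)$. By (d), a path of length $\lesssim|p-\tilde p|$ joins $\tilde p$ to a point $p^*\in F_p$. As $H$ preserves fibres and weights, (b) gives $|Hp-Hp^*|\approx|p-p^*|$. Hence $|Hp-H\tilde p|\lesssim|p-\tilde p|$.

By symmetry we may now assume $\sigma(p)+\sigma(\tilde p)\lesssim|p-\tilde p|$. Since $H$ preserves $r$, we may also assume that $|p-\tilde p|/r(p)$ is small. Then both points lie in the thin zone, near the same tangent line. Lift them to nearby values of $\tau$. Let $B$ and $\tilde B$ be the clusters whose zones or annuli contain them, and let $j$ be the level of the smallest cluster containing both.

Each point is within $O(\sigma)$ of its centre arc, and these arcs have bounded derivative in $t$. If neither cluster contains the other, then $\ord(c_B-c_{\tilde B})=q_j$. Otherwise $\ord(c_B-c_{\tilde B})\ge q_j$ and $r^{q_j}\lesssim\sigma(p)+\sigma(\tilde p)$. In both cases
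$$|p-\tilde p|+\sigma(p)+\sigma(\tilde p)\approx|t(p)-t(\tilde p)|+r^{q_j}+\sigma(p)+\sigma(\tilde p).$$
The same estimate holds in $X'$. The number $j$ can be read from the diagram. Transport the points $\beta_i\pi(p)$ along the short arc from $\theta(p)$ to $\theta(\tilde p)$; then $j$ is the last level at which they agree with $\beta_i\pi(\tilde p)$. So $H$ preserves $j$, and changes the right-hand side by a bounded factor. This gives $|Hp-H\tilde p|\lesssim|p-\tilde p|$.
\end{proof}

\begin{proof}[Proof that equivalent germs have isomorphic diagrams]
Let $h:(X,0)\to(X',0)$ be a bi-Lipschitz homeomorphism. Then $r'\circ h\approx r$. Extend $\sigma$ by zero to the arcs removed from $X^*$, and likewise $\sigma'$.

\medskip
\noindent{\bf Claim 1.} {\it We have $\sigma'\circ h\approx\sigma$.}

\begin{proof}[Proof of Claim 1]
By symmetry, it suffices to exclude a sequence of points $p\to0$ with $\delta:=\sigma'(h(p))>0$ and $\sigma(p)=o(\delta)$. Apply (d) in $X'$ and pull back by $h$. Then $p$ has a neighbourhood $U$, containing a ball of $X$ of radius $\approx\delta$, which is uniformly bi-Lipschitz to $D\times F$. Here $D$ is a round ball of radius $\delta$, the point $p$ lies over its centre, and $F$ has bounded cardinality.

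Since $\delta\lesssim r(p)$, the point $p$ is in the thin zone. Between the scales $\sigma(p)$ and $r(p)$, the annuli around $p$ realize every value of $|\xi|$, except for at most $k+1$ ranges of bounded ratio. After passing to a subsequence, there are therefore a retained cluster $B$, of some level $i$, and numbers $\ell$ such that
$$\sigma(p)+r^{q_i}=o(\ell),\qquad \ell=o\big(\min(\delta,r^{q_{i-1}})\big),\qquad |w(p)-c_B(\tau(p))|=o(\ell).$$

Suppose that $\Lambda_B$ has at least two elements. Translate $p$ to the origin and magnify by $1/\ell$. The centre arc converges to a complex line, and $X$ converges to the union of the planes spanned by this line and the vectors $(0,\lambda)$, $\lambda\in\Lambda_B$. The limit is not a topological manifold, since the line has real codimension two and disconnects it. However, by the Arzel\`a--Ascoli theorem, a subsequential limit of $U$ is bi-Lipschitz to the product of $\R^4$ with a finite set. This is a contradiction.

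So all near sheets of $A_B$ are tangent. Since $A_B$ is active, two of them satisfy \eqref{contact} with $\alpha_1\ne0$. Fix $\tau=\tau(p)$, and let $|\xi|$ range over $[\ell/R,R\ell]$, with $R\to\infty$ slowly. Let $p_1,p_2\in U$ be the points of these two sheets over $\xi$. Their distance $\rho$ is $o(|\xi|)$.

The points $p_1,p_2$ lie in different components of $U$. Otherwise a path of length $O(\rho)$ would join them, although they lie on different sheets at $p_1$. Let $p_3$ be the point of the component of $p_2$ with the same $D$-coordinate as $p_1$. Then $|p_1-p_3|\lesssim\rho$, and a path of length $O(\rho)$ joins $p_3$ to $p_2$. So $p_3$ and $p_2$ lie on the same sheet at $p_1$, and (d) gives $|p_1-p_3|\approx\rho$.

Thus $\rho$ is always comparable to one of the boundedly many distances of $F$. But $\rho\approx r^{\alpha_0}|\xi|^{\alpha_1}$ sweeps out an interval whose endpoints have ratio tending to infinity. This is again a contradiction.
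\end{proof}

It follows that $s'\circ h-s\to0$ as $r\to0$, uniformly where $s$ is bounded. Choose $s_i\in(q_{i-1},q_i)$ for $1\le i\le k+1$, and put $s_0=1$. For each small $r$, identify $M$ with the part $\{s\le s_{k+1}\}$ of the level set of $r$, sending $E_i$ to $\{s=s_i\}$ and $M_i$ to $\{s_i\le s\le s_{i+1}\}$. We do this by stretching fixed collars of $\partial V_i$ which preserve the projections to $\Theta_i$. Call the embedding $\iota_r$, and put
$$\bar h=\pi'\circ h\circ\iota_r:M\to M'.$$
For small $r$ this map sends $M_i$ into $M_i'$ and $E_i$ into $E_i'$.

Consider the sets $\{s\in J,\ r<r_1\}$, where $J$ is $[s_i,s_j]$ with $j\geq i$ and $j\ge1$, or a slightly larger interval. By the product structure, the inclusion given by slightly enlarging $J$ and increasing $r_1$ is a homotopy equivalence. Both $h$ and $h^{-1}$ send such a set into a larger one of this kind. Hence $\bar h$ is a homotopy equivalence on each $M_i$, $E_i$ and $M_{\ge i}$. The map built in the same way from $h^{-1}$ is a homotopy inverse on each of them.

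Fix Riemannian metrics on $V_i'$, $K_i'$ and $\Theta_i'$, and lift them to the coverings.

\medskip
\noindent{\bf Claim 2.} {\it As $r\to0$, the following hold uniformly.
\begin{enumerate}
\item[(i)] The restriction of $\bar h$ to a fibre of $M_i\to V_i$ or $E_i\to K_i$ is within $o(1)$ of a weight-preserving bijection onto a fibre.
\item[(ii)] The image under $\beta_i'\bar h$ of a fibre of $\beta_i$ has diameter $o(1)$.
\end{enumerate}}

\begin{proof}[Proof of Claim 2]
Suppose that each sheet at $p$ is either \emph{close}, at distance at most $\eta\sigma(p)$ from $p$, or at distance at least $\gamma\sigma(p)$. Suppose the same at $h(p)$, and let $\eta$ be small compared with $\gamma$ and the constants of $h$. A piece of a close sheet of size $\sqrt\eta\,\sigma(p)$ is connected, so by Claim 1 it is mapped into one close sheet at $h(p)$. The same holds for $h^{-1}$. Thus $h$ matches the close sheets at $p$ bijectively with those at $h(p)$. The matching is locally constant in $p$, and preserves distances from the base point up to a bounded factor.

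Fix a large $R$. First let $p\in A_i$ satisfy $Rr^{q_i}\le\sigma(p)\le r^{q_{i-1}}/R$. Then all sheets at $p$ and at $h(p)$ are close, so their fibres are matched. Follow a pair of sheets through this whole region. By (b) and Claim 1, $r^{\kappa(s)}\approx r^{\kappa'(s)}$ throughout. Hence $\kappa=\kappa'$ as affine functions.

For $p\in X_i$, call $F_p$ the \emph{fibre of level $i$} of $p$. For $p$ in an adjacent annulus, use this name for the set formed by $p$ and the points of $F_p$ with $\kappa(q_i)>q_i$. By (c), $\pi$ maps it onto a fibre of $M_i\to V_i$. The matching just found respects these subsets and their weights.

It remains to treat the points with $\sigma(p)$ within a factor $R$ of $r^{q_i}$. For these, the sheets through the fibre of level $i$ are at distance $o(\sigma)$ from $p$. All the others are at distance at least $\gamma(R)\sigma$. So for small $r$ the fibres of level $i$ are matched. Letting $r\to0$ along a pair of sheets shows that the weights agree.

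Finally, $\iota_r$ sends fibres to sets of diameter $o(\sigma)$. Indeed, the relevant affine functions $\kappa(s)-s$ are positive at both ends of the intervals used. So $h$ sends each point of such a set to a point joined to its matched point by a path of length $o(\sigma')$. By (a), $\pi'$ sends this path to one of length $o(1)$. This proves (i).

The image under $\iota_r$ of a fibre of $\beta_i$ has diameter $O(r^{s_i})$, and so has its image under $h$. Each point of the latter is within $O(r^{s_i})$ of the centre arc of its cluster of level $i$. The centres of distinct clusters of that level are $\gtrsim r^{q_{i-1}}$ apart. Since $s_i>q_{i-1}\ge1$, we get (ii).
\end{proof}

We now choose two vector fields $W_\theta$ and $W_\psi$ on $M'$. On the tori $K_i'$ take $\partial_\theta$ and $\partial_\psi$, and lift them to $\partial V_i'$. Extend them over $V_i'$ so that, for $i\ge1$, they project to $\partial_\theta$ and to $0$ on $\Theta_i'$. Then lift them to $M'$. Their flows are automorphisms of the diagram.

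Given a map $f:M\to M'$ and a continuous function $\phi:M\to\R$, we can \emph{push} $f$ along either field, moving $f(z)$ by the flow for time $\phi(z)$. This is a homotopy preserving the pieces. Suppose that $f$ is a morphism and that $\phi$ is constant on the fibres of all the coverings, and also on those of $\beta_1$ if the field is $W_\theta$. Then the push is a homotopy through morphisms.

\medskip
\noindent{\bf Claim 3.} {\it For small $r$, the map $\bar h$ is homotopic to a morphism $f$ through maps preserving the pieces. The maps induced by $f$ on $V_i$, $K_i$ and $\Theta_i$ are homotopy equivalences.}

\begin{proof}[Proof of Claim 3]
We make three moves, each of size $o(1)$. Such moves preserve (i) and (ii).

First, by (ii) we can average $\beta_1'\bar h$ over the fibres of $\beta_1$. Push along $W_\theta$ to reach this average, extending the small time function over $M_0$. Now $\beta_1'\bar h$ is constant on the fibres of $\beta_1$. Since $\Theta_i'\to\Theta_1'$ is a covering onto its image, (ii) shows that $\beta_i'\bar h$ is constant on the fibres of $\beta_i$ for every $i$.

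Next, the image in $K_i'$ of a fibre of $E_i\to K_i$ is a small subset of one $\psi$-circle. Push along $W_\psi$ to move its points to their mean, again extending the small time function over $M$.

Last, the image in $V_i'$ of a fibre of $M_i\to V_i$ is small, and for $i\ge1$ it lies in one fibre of $V_i'\to\Theta_i'$. On the boundary it is a single point, being a small subset of a fibre of a covering of tori. Choose metrics, on $V_0'$ and on the fibres of $V_i'\to\Theta_i'$, which are products near the boundary. Move the points along geodesics to their centre of mass, and lift this homotopy to $M_i'$. It is constant on the boundary.

The resulting map $f$ sends fibres into fibres. Distinct points of a fibre of $M'$ are a definite distance apart, so (i) shows that $f$ is a morphism.

The map $f:M_i\to M_i'$ is the pullback of the induced map $V_i\to V_i'$ along a surjective covering. The two maps have the same homotopy fibres, so the induced map is a homotopy equivalence. The same argument applies to $K_i$.

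Let $f'$ be the morphism obtained from $h^{-1}$, and let $f_i,f_i'$ be the maps induced between $\Theta_i$ and $\Theta_i'$. Then $f_i'f_i\beta_i$ is homotopic to $\beta_i$. Each circle of $\Theta_i$ is covered with nonzero degree by a loop in $M_{\ge i}$. So $f_i'f_i$ preserves each circle and has degree one on it. The same holds for $f_if_i'$.
\end{proof}

\noindent{\bf Claim 4.} {\it There is an isomorphism of diagrams which is an isometry on $\Theta_1$ and is affine on each $K_i$.}

\begin{proof}[Proof of Claim 4]
On each circle of $\Theta_1$ we can write $f_1(\theta)=\pm\theta-\phi(\theta)$ with $\phi$ real valued. Pull $\phi$ back to $M_{\ge1}$, extend it over $M_0$ through a function on $V_0$, and push along $W_\theta$. Now $f_1$ is an isometry. Each $f_i$ is then both a local diffeomorphism and a homotopy equivalence, hence a diffeomorphism.

On a torus of $K_i$ with angles $(\vartheta,\psi)$, the second component of the induced map has the form $\pm\psi+j\vartheta-\phi(\vartheta,\psi)$, with $j\in\Z$ and $\phi$ real valued. Extend these functions $\phi$ from $\partial V_i$ over $V_i$, and push along $W_\psi$. The maps $K_i\to K_i'$ become affine diffeomorphisms. Since $f$ is bijective on fibres and preserves weights, the maps $E_i\to E_i'$ and $\partial V_i\to\partial V_i'$ are now diffeomorphisms too.

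It remains to deform $V_i\to V_i'$ rel boundary to a diffeomorphism, over $\Theta_i'$ when $i\ge1$. Such a homotopy lifts to a homotopy of morphisms.

Let $i\ge1$. Our map is a homotopy equivalence of surface bundles over a diffeomorphism of circles, so it is a homotopy equivalence on fibres. These have no closed component. On each circle, use Theorem \ref{top} to make the map a diffeomorphism on one fibre. Cut the circle there, and trivialize the bundles so that the boundary values are constant. We obtain a path of maps rel boundary joining two diffeomorphisms, and by Theorem \ref{top} these are joined by an isotopy rel boundary. The components of the space of maps with fixed boundary values are contractible, because the surfaces are aspherical and have boundary. So the path can be deformed to the isotopy.

Let $i=0$, and consider a component of $V_0$. It is a circle bundle over a compact orientable surface $\Sigma$. If $\Sigma$ is neither a disc nor a sphere, Theorem \ref{top} applies. The two remaining cases are recognized by the fundamental group, so they occur for $X$ and $X'$ together.

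If $\Sigma$ is a disc, we have a homotopy equivalence of solid tori. Its boundary map preserves meridians, so it extends to a diffeomorphism. The two extensions are homotopic rel boundary, since $\pi_2$ and $\pi_3$ of a solid torus vanish.

If $\Sigma$ is a sphere, both components are the lens space $L(e,1)$, where $e$ is the order of the fundamental group. The part of $M$ above is disjoint from the rest of $M$, so we may redefine $f$ on it. Choose any diffeomorphism of the two lens spaces, and generators of the fundamental groups which correspond under it. Let $g,g'$ be their monodromies on fibres $F,F'$. The morphism $f$ identifies $(F,g)$ with $(F',g'^j)$ for some $j$ prime to $e$. We need $g'^j$ to be conjugate to $g'$ by a weight-preserving permutation.

The weights satisfy the ultrametric inequality. So $F'$ splits into the classes of the relation ``equal, or of weight larger than the least weight''. The conjugacy class of $g'$ is determined by its cycles on these classes, together with the conjugacy class of the return map of each cycle. The power $g'^j$ has the same cycles as sets, and its return maps are the $j$-th powers of those of $g'$. Induction on the cardinality of $F'$ gives the conjugacy. Thus the chosen diffeomorphism lifts to the weighted coverings.
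\end{proof}

Claim 4 completes the proof of Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{sub}
If two reduced complex surface germs of pure dimension are bi-Lipschitz homeomorphic for the outer metric, they are so by a subanalytic homeomorphism. In particular they are blow-spherically equivalent.
\end{corollary}

\begin{proof}
Use the same $\epsilon$ for both germs, and semialgebraic $C^2$ partitions of unity. The coverings of Theorem \ref{dec} are then subanalytic up to the origin, provided we use $|\xi|$ in place of $s$ on the annuli.

The $V_i$ are compact real analytic manifolds with boundary, and the isomorphism of Claim 4 is analytic on $\partial V_i$. Approximate $V_i\to V_i'$ in the $C^1$ topology by a subanalytic map with the same boundary values and the same projection to $\Theta_i'$. To do so, approximate it analytically, correct it in a collar, and project to the correct fibre. A close approximation is a diffeomorphism homotopic to the original one rel boundary, so it lifts to an isomorphism.

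The resulting map $H$ preserves $r$ and $|\xi|$. On each zone and annulus it is a continuous lift of a subanalytic map through finite subanalytic coverings. Hence it is subanalytic. The last assertion follows from \cite[Remark 1]{BFG}.
\end{proof}

\begin{remark}
For $w_1w_2=t^l$ with $l\ge3$, the thin zone surrounds the $t$-axis. Its annulus has two non-tangent sheets, and at rate $l/2$ we find the curve $y_1y_2=1$. Up to product layers, the diagram consists of two solid tori of rate $1$ joined by a thickened torus of rate $l/2$. All the coverings have degree one. In general, the degree of $M_0\to V_0$ over a direction is its directional multiplicity in the sense of \cite{BFG}. The rates and the bundles $\beta_i$ play the role of the rates and foliations in the inner classification of \cite{BNP}.
\end{remark}

\begin{remark}
The monodromy of the coverings is needed. Let $C$ be a smooth projective curve of positive genus, and $L$ a line bundle on $C$ of large degree. Let $\tilde C\to C$ be an unramified Galois covering with group $G$ of order four, and let $\tilde L$ be the pullback of $L$. Map the total space of $\tilde L^{-1}$ to affine space by bases of $H^0(C,L)$ and $H^0(\tilde C,\tilde L^2)$.

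The image $X_G$ has an isolated singularity, and its tangent cone is the cone over $C$. Every direction is flat, with four sheets at mutual distance $\approx r^2$. So the diagram is the pullback of $\tilde C\to C$ to the tangent link, with all weights equal to $2$. For $G=\Z/4$ and $G=(\Z/2)^2$, the two germs are inner metrically conical with diffeomorphic links, hence inner equivalent. They also have the same tangent cone, multiplicity and contact orders. Their monodromy groups differ, so by Theorem \ref{main} they are not outer equivalent.
\end{remark}

\end{document}
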